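\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Leb}{\mathscr L}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Eulerian solutions with critical dual density]{Eulerian solutions to the semigeostrophic equations on the 2-torus: the critical integrability of the dual density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the semigeostrophic equations on the 2-dimensional torus have a global weak Eulerian solution whenever the initial dual density belongs to $L^{3/2}$, and that the exponent $3/2$ cannot be lowered. The density may vanish, so fronts are allowed. The velocity lies in $L^r$ if the density lies in $L^{1+r/2}$, and this is optimal for every $r\geq1$. For densities bounded away from zero and infinity, we show that the velocity is H\"older continuous and has a unique Regular Lagrangian Flow.
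\end{abstract}

\maketitle

\section{Introduction}

The semigeostrophic equations describe atmospheric motions dominated by the rotation of the Earth, and they are a classical model for the formation of fronts (see \cite{Cu}). On the torus $\T^2=\R^2/\Z^2$, the pressure $p_t=p(\cdot,t)$ and the velocity $u_t=u(\cdot,t)$ solve
\begin{equation}\label{SG}
\begin{cases}
\partial_tJ\nabla p_t+J\nabla^2p_t\,u_t+\nabla p_t+Ju_t=0\\
\nabla\cdot u_t=0,
\end{cases}
\qquad J:=\begin{pmatrix}0&-1\\1&0\end{pmatrix},
\end{equation}
with $p_0$ given. Functions on $\T^2$ are regarded as periodic functions on $\R^2$, and integrals in space are over $\T^2$ unless otherwise stated.

We call a function $P:\R^2\to\R$ \emph{admissible} if it is convex and $p:=P-|x|^2/2$ is periodic. Cullen's stability principle asks that $P_t=p_t+|x|^2/2$ be admissible at all times. If $(\nabla P)_\sharp\Leb=\rho\Leb$, where $\Leb$ is the Lebesgue measure on $\T^2$, we call $\rho$ the \emph{dual density} of $P$. Formally, the dual density of $P_t$ solves the \emph{dual problem}
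\begin{equation}\label{dual}
\partial_t\rho_t+\nabla\cdot(U_t\rho_t)=0,\qquad U_t(y)=J\bigl(y-\nabla P_t^*(y)\bigr),\qquad(\nabla P_t)_\sharp\Leb=\rho_t\Leb,
\end{equation}
where $P_t^*$ is the Legendre transform of $P_t$. The velocity is then recovered as
\begin{equation}\label{vel}
u_t=\bigl(\partial_t\nabla P_t^*+\nabla^2P_t^*\,U_t\bigr)\circ\nabla P_t.
\end{equation}

Weak solutions of \eqref{dual} go back to Benamou and Brenier \cite{BB}, and Lagrangian solutions in physical space to Cullen and Feldman \cite{CF}. Neither construction produces a velocity field $u$. Global solutions of \eqref{SG} itself were obtained by Ambrosio, Colombo, De Philippis and Figalli \cite{ACDF}, under the assumption
\begin{equation}\label{pinch}
0<\lambda\leq\rho_0\leq\Lambda<\infty.
\end{equation}
They combined the $W^{2,1}$ estimate for the Monge--Amp\`ere equation \cite{DF} with an argument of Loeper \cite{Lo} to show that \eqref{vel} is an $L^1$ function. The estimates of \cite{DFS,Sch} raise this to $L^{1+\e}$, and \cite{ACDF2} treats convex domains in $\R^3$, again for densities locally bounded away from zero and infinity. Under \eqref{pinch} it is also known that $\partial_tP_t$ is H\"older continuous in space (see \cite{Le}, and \cite{CGLWZ} for three dimensions). Recently, Mooney and Sen \cite{MS} proved that $u$ is locally bounded in the special case of rotating waves whose density lies locally between positive constants.

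Assumption \eqref{pinch} forces $\nabla p_t$ to be continuous, and so it excludes fronts. It is also essential to the method of \cite{ACDF}, since the $W^{2,1}$ estimate fails without a lower bound on the density \cite{Mo}. In the opposite direction, Feldman and Tudorascu \cite{FT} showed that Eulerian solutions with mild time regularity cannot have point masses in dual space.

Here we remove both bounds in \eqref{pinch} and find exactly the Lebesgue spaces in which existence holds. The notion of solution is that of \cite{CF,ACDF}.

\begin{definition}\label{def}
Let $T\in(0,\infty]$. A pair $(p,u)$ is a \emph{weak Eulerian solution} of \eqref{SG} on $[0,T)$ if:
\begin{enumerate}
\item[-] $u\in L^\infty((0,T),L^1(\T^2))$, $p\in L^\infty((0,T),W^{1,\infty}(\T^2))$, and $P_t$ is admissible for all $t$;
\item[-] $\nabla\cdot u_t=0$ in the sense of distributions, for a.e.\ $t$;
\item[-] for all $\phi\in C_c^\infty(\T^2\times[0,T))$,
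\begin{equation}\label{weak}
\int_0^T\!\!\int\Bigl\{J\nabla p_t\,(\partial_t\phi_t+u_t\cdot\nabla\phi_t)-(\nabla p_t+Ju_t)\phi_t\Bigr\}\,dx\,dt+\int J\nabla p_0\,\phi_0\,dx=0.
\end{equation}
\end{enumerate}
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
Let $P_0$ be admissible, with dual density $\rho_0\in L^{3/2}(\T^2)$. Then \eqref{SG} has a weak Eulerian solution on $[0,\infty)$ with initial datum $p_0$, such that $\nabla p\in C([0,\infty),L^1(\T^2))$ and
\begin{equation}\label{mainest}
\|u\|_{L^\infty((0,\infty),L^r(\T^2))}\leq Cr\Bigl(\int\rho_0^{1+r/2}\,dy\Bigr)^{1/r}\qquad\forall\,r\in[1,\infty),
\end{equation}
where $C$ is an absolute constant.
\end{theorem}

In particular $u_t$ is exponentially integrable when $\rho_0$ is bounded, for instance when $\rho_0=\mathbf 1_E/|E|$ for an arbitrary set $E$ of positive measure. All the exponents in Theorem~\ref{main} are optimal.

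\begin{theorem}\label{sharp}
Let $1\leq r<\infty$ and $1\leq q<1+r/2$. There is an admissible $P_0\in C^1(\R^2)$, with dual density in $L^q(\T^2)$, such that for no $T>0$ does \eqref{SG} have a weak Eulerian solution on $[0,T)$ with initial datum $p_0$ and $u\in L^\infty((0,T),L^r(\T^2))$. In particular, for every $q<3/2$ there are data with $\rho_0\in L^q(\T^2)$ which admit no solution in the sense of Definition~\ref{def}.
\end{theorem}

We also strengthen the conclusion of \cite{ACDF} under its original hypothesis.

\begin{theorem}\label{holder}
Assume \eqref{pinch}, and let $\rho_t$ be a solution of \eqref{dual} as in Theorem~\ref{thm:dual}. Then the field \eqref{vel} has a representative with $\|u\|_{C^{0,\alpha}(\T^2\times[0,\infty))}\leq C$, where $\alpha\in(0,1)$ and $C$ depend only on $\lambda$ and $\Lambda$. Moreover, $u$ has a unique Regular Lagrangian Flow.
\end{theorem}

The last assertion answers a question raised in \cite[Section 6]{ACDF}.

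The proofs do not estimate the two terms of \eqref{vel} separately. We use instead the classical fact that, at each time, the stream function of $u$ solves an elliptic equation (see \cite{Cu,MO,Si}). This is a linearized Monge--Amp\`ere equation. After the pressure is added to the stream function, its right hand side involves only $\det\nabla^2P$. Our main tool is a gradient estimate for this equation whose constant does not depend on $P$ at all (Lemma~\ref{lem:grad}).

That estimate starts from an observation of Wang and Zhou \cite{WZ}: after a partial Legendre transform, a derivative of a solution of the homogeneous equation is a quotient of two adjoint solutions. They use Harnack's inequality, which requires two-sided bounds on $\det\nabla^2P$. We replace it by an integral identity and an argument with crossing curves, a device familiar in planar elliptic theory (compare \cite{Se,Sa}). To go below $r=2$ we use an obstacle problem in place of a Calder\'on--Zygmund decomposition. This idea comes from recent work on dimension-free weak type inequalities (see \cite{CCLZ,Ou,SS} and the references there). Theorem~\ref{holder} relies on the main theorem of \cite{WZ}, while Theorems~\ref{main} and \ref{sharp} do not.

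Section~\ref{sec:prel} collects the known results that we need, and Section~\ref{sec:est} contains the estimates on the velocity at a fixed time. Theorems~\ref{main}, \ref{sharp} and \ref{holder} are proved in Sections~\ref{sec:ex}, \ref{sec:non} and \ref{sec:flow}. Section~\ref{sec:open} discusses what remains open, and the Appendix contains the computations for the partial Legendre transform.

\section{Optimal maps on the torus and the dual problem}\label{sec:prel}

The first statement gathers results of \cite{Cor,Caf,DF}; see \cite[Theorems 2.1 and 2.2]{ACDF}. An admissible $P$ will be called \emph{regular} if $P\in C^\infty$ and $\nabla^2P>0$ everywhere.

\begin{theorem}[Optimal maps on $\T^2$]\label{thm:OT}
Every admissible $P$ satisfies $|\nabla p|\leq\sqrt2/2$. Every probability density $\rho$ on $\T^2$ is the dual density of an admissible $P$, unique up to a constant. If $0<\lambda\leq\rho\leq\Lambda$, then $P\in W^{2,1}_{\rm loc}$, and $\nabla P$, $\nabla P^*$ are inverse to each other and H\"older continuous on $\T^2$, with exponent and norm controlled by $\lambda,\Lambda$. If in addition $\rho$ is smooth, then $P$ is regular.
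\end{theorem}

Uniqueness and compactness give the usual stability property: if $\rho^n\Leb\rightharpoonup\rho\Leb$, then $\nabla P^n\to\nabla P$ a.e. If also $\lambda\leq\rho^n\leq\Lambda$, then $\nabla P^n\to\nabla P$ and $\nabla P^{n*}\to\nabla P^*$ uniformly.

The second statement is taken from \cite{BB} and \cite[Theorems 1.2 and 3.1, Proposition 3.3]{ACDF}.

\begin{theorem}[Solutions with two-sided bounds]\label{thm:dual}
Assume \eqref{pinch}. Then \eqref{dual} has a distributional solution on $[0,\infty)$, weakly continuous in time, with $\lambda\leq\rho_t\leq\Lambda$. Moreover $\nabla P^*\in W^{1,1}_{\rm loc}(\R^2\times[0,\infty))$, and the pair $(p,u)$, with $u$ given by \eqref{vel}, is a weak Eulerian solution of \eqref{SG}.
\end{theorem}

By stability, $\nabla P$, $\nabla P^*$ and $U$ are continuous in space and time. The field $U_t$ is divergence-free and uniformly $BV$, so $\rho$ is transported by a measure-preserving flow \cite{Am}. Hence
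\begin{equation}\label{casimir}
\int\Theta(\rho_t)\,dy=\int\Theta(\rho_0)\,dy\qquad\text{for all $t\geq0$ and all continuous $\Theta$.}
\end{equation}

The rest of this section is needed only for Theorem~\ref{holder}. The \emph{sections} of a convex function $P$ are the sets
\[
S(x,h):=\{x':P(x')<P(x)+\nabla P(x)\cdot(x'-x)+h\}.
\]
Let $P$ be regular with $\lambda\leq\rho\leq\Lambda$. There are $c,C,\gamma>0$, depending only on $\lambda,\Lambda$, such that for $0<h\leq1$
\begin{equation}\label{sections}
\begin{gathered}
ch\leq|S(x,h)|\leq Ch,\qquad B_{ch}(x)\subset S(x,h)\subset B_{Ch^\gamma}(x),\\
S(x',ch)\subset S(x,h)\qquad\forall\,x'\in S(x,h/2).
\end{gathered}
\end{equation}
The comparison with balls follows from the H\"older continuity of $\nabla P$ and $\nabla P^*$. For the other two properties see \cite[Chapter 3]{Gu}. A section is \emph{normalized} if it lies between two concentric balls of radii $1$ and $2$.

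\begin{theorem}[{\cite[Theorem 1.1]{WZ}}]\label{thm:WZ}
Let $\varphi$ be smooth and strictly convex near the closure of its normalized section $S(0,1)\subset\R^2$, with $0<\lambda'\leq\det\nabla^2\varphi\leq\Lambda'$. Every bounded smooth solution of $\cof(\nabla^2\varphi):\nabla^2\zeta=0$ in $S(0,1)$ satisfies
\[
\|\nabla\zeta\|_{C^{0,\alpha_0}(S(0,1/2))}\leq C\osc_{S(0,1)}\zeta,
\]
where $\alpha_0\in(0,1)$ and $C$ depend only on $\lambda',\Lambda'$.
\end{theorem}

By John's lemma, $S=S(x,h)$ is normalized by an affine map whose linear part has norm at most $C\diam(S)/|S|\leq Ch^{\gamma-1}$. So, for $P$ as in \eqref{sections} and $h\leq1$, any solution of $\cof(\nabla^2P):\nabla^2\zeta=0$ in $S(x,h)$ satisfies
\begin{equation}\label{WZscaled}
\sup_{S(x,h/2)}|\nabla\zeta|\leq Ch^{\gamma-1}\osc_{S(x,h)}\zeta,\qquad[\nabla\zeta]_{C^{0,\alpha_0}(S(x,h/2))}\leq Ch^{-2}\osc_{S(x,h)}\zeta.
\end{equation}

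\section{The stream function and the estimates on the velocity field}\label{sec:est}

Throughout this section $P$ is regular, $\int p=0$, and $\rho$ is the dual density of $P$. We set
\[
g:=\det\nabla^2P,\qquad A:=\cof\nabla^2P=J^T\nabla^2P\,J,\qquad L\zeta:=\nabla\cdot(A\nabla\zeta)=A:\nabla^2\zeta.
\]
Since $\rho(\nabla P)=1/g$, for every continuous $\Theta$ we have
\begin{equation}\label{cov}
\int g\,dx=1,\qquad\int\Theta(1/g)\,dx=\int\rho\,\Theta(\rho)\,dy.
\end{equation}
Let $\psi\in C^\infty(\T^2)$ be the solution, unique up to a constant, of
\begin{equation}\label{stream}
L\psi=\Delta p,
\end{equation}
and define $u[P]:=J\nabla\psi$. Equation \eqref{stream} says that $\nabla^2P\,u[P]-J\nabla p$ is curl-free. This field also has zero average, so
\begin{equation}\label{isgrad}
\nabla^2P\,u[P]-J\nabla p\quad\text{is the gradient of a periodic function.}
\end{equation}
The first equation in \eqref{SG} can be written as $\partial_t\nabla p+\nabla^2P\,u=J\nabla p$, so $u[P]$ is the velocity that \eqref{SG} associates with $P$. Since $LP=2g$ and $L(|x|^2/2)=\Delta P$, the functions $\theta:=(\psi+p)/2$ and $w:=|x|^2/2-\psi$ satisfy
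\begin{equation}\label{thetaw}
L\theta=g-1,\qquad Lw=2.
\end{equation}

The next proposition is the core of the paper.

\begin{proposition}[Integrability of the velocity]\label{prop:int}
There is an absolute constant $C$ such that, for every regular $P$, the field $u=u[P]$ satisfies
\begin{align}
\|u\|_{L^r}&\leq Cr\Bigl(\int\rho^{1+r/2}\,dy\Bigr)^{1/r}&&\forall\,r\in[1,\infty),\label{Lr}\\
\int(|u|-k)_+\,dx&\leq C\int\Theta_k(\rho)\,dy&&\forall\,k>0,\label{tail}
\end{align}
where
\[
\Theta_k(s):=\int_k^\infty\frac{s^2}{s+\tau^2}\,d\tau=s^{3/2}\arctan\bigl(\sqrt s/k\bigr).
\]
\end{proposition}

Note that $\Theta_k$ is convex on $[0,\infty)$, being an integral of convex functions.

The proof needs three lemmas. The map $x\mapsto z:=(\partial_1P(x),x_2)$ is a diffeomorphism of $\R^2$ which commutes with integer translations. We use the same letter for a function in the two systems of coordinates, and we write $D_1,D_2$ for the derivatives with respect to $z_1,z_2$. Let
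\[
m:=1/\partial_{11}P,\qquad M\phi:=gD_1^2\phi+D_2^2\phi,\qquad M^*\phi:=D_1^2(g\phi)+D_2^2\phi,
\]
so that $dx=m\,dz$. The following identities are verified in the Appendix. For $L\zeta=0$, part (i) is in \cite[Section 3]{WZ}.

\begin{lemma}[Partial Legendre variables]\label{lem:PL}\leavevmode
\begin{enumerate}
\item[(i)] $M^*(m\,\partial_1\zeta)=D_1(m\,L\zeta)$ for every $\zeta\in C^\infty(\R^2)$. In particular, $M^*m=0$.
\item[(ii)] There is $\hat p\in C^\infty(\T^2)$ with $|\hat p|\leq1/2$ and $M\hat p=1-g$.
\end{enumerate}
\end{lemma}

The ellipticity of $M$ is not controlled. The bounded function $\hat p$ is a substitute for it.

\begin{lemma}[Oscillation bound]\label{lem:osc}
If $\phi\in C^\infty(\T^2)$ and $|M\phi|\leq1+g$, then $\osc\phi\leq282$.
\end{lemma}

\begin{proof}
We work in the $z$-plane. For a unit vector $e$ define
\[
b_e(z):=12\,z\cdot e+(z\cdot e)^2-(z\cdot Je)^2+\tfrac12|z|^2+2(e_1^2-e_2^2)\,\hat p(z).
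\]
Since $M[(z\cdot e)^2-(z\cdot Je)^2]=2(e_1^2-e_2^2)(g-1)$, we have $Mb_e=1+g$. Moreover
\[
b_e\geq-14\ \text{ in }B_1,\qquad b_e\leq127\ \text{ in }\overline B_6,\qquad b_e\leq-17\ \text{ on }\partial B_6\cap\{z\cdot e\leq0\}.
\]
For the last bound, note that if $|z|=6$ and $z\cdot e=-s\in[-6,0]$, then $b_e(z)\leq2s(s-6)-17$.

Add a constant so that $\max\phi=N=-\min\phi$, and suppose that $N>141$. By periodicity $\phi$ has a maximum point $z^+\in B_1$. Let $O$ be the component of $\{\phi>0\}\cap B_6$ containing $z^+$. Since $M(\phi+b_e)\geq0$, the maximum principle gives $z\in\partial O$ with $\phi(z)+b_e(z)\geq N-14$. Then $\phi(z)\geq N-141>0$, so $z\in\partial B_6$. Also $b_e(z)\geq-14$, so $z\cdot e>0$.

As $e$ is arbitrary, some path component $E^+$ of $\{\phi>0\}\cap\overline B_6$ meets every open half of the circle $\partial B_6$. The same holds for some path component $E^-$ of $\{\phi<0\}\cap\overline B_6$. By compactness, a finite subset of $E^+\cap\partial B_6$ already meets every open half circle. It divides $\partial B_6$ into open arcs, each shorter than a half circle, and $E^-\cap\partial B_6$ cannot lie in only one of them. So there are two points of $E^+$ on $\partial B_6$ which separate two points of $E^-$ on $\partial B_6$. A path in $E^+$ joining the first pair must meet a path in $E^-$ joining the second. This is impossible, because $\phi$ has opposite signs on the two paths.
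\end{proof}

\begin{lemma}[Gradient estimate]\label{lem:grad}
Let $\zeta\in C^\infty(\T^2)$ and $i\in\{1,2\}$. There is $a\in\R$ such that $V:=|\partial_i\zeta-a|$ satisfies
\begin{equation}\label{gradr}
\int V^r(1+g)\,dx\leq Cr^2\int V^{r-2}\,\frac{(L\zeta)^2}{g}\,dx\qquad\forall\,r>2.
\end{equation}
Moreover,
\begin{equation}\label{grad2}
\int|\nabla\zeta|^2\,dx\leq C\int\frac{(L\zeta)^2}{g}\,dx\qquad\forall\,\zeta\in W^{2,2}(\T^2).
\end{equation}
The constant $C$ is absolute.
\end{lemma}

\begin{proof}
Exchanging the coordinates if necessary, we take $i=1$. Set $v:=\partial_1\zeta$, $f:=L\zeta$, and $\Gamma(\phi):=g(D_1\phi)^2+(D_2\phi)^2$. By Lemma~\ref{lem:PL}(i) and the chain rule, for $K\in C^2(\R)$,
\[
M^*\bigl(mK(v)\bigr)=K'(v)\,D_1(mf)+mK''(v)\Gamma(v).
\]
We multiply by $\Phi\in C^\infty(\T^2)$, integrate by parts in $z$, and use $m\,dz=dx$. This gives
\begin{equation}\label{identity}
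-\int K(v)\,M\Phi\,dx=\int\Phi K''(v)\bigl(fD_1v-\Gamma(v)\bigr)\,dx+\int fK'(v)D_1\Phi\,dx.
\end{equation}

We now choose $K$ and $\Phi$. Let $a$ be a median of $v$ for the probability measure $\mu:=\frac12(1+g)\,dx$, and let $a'>a$. Take $\kappa\in C^\infty(\T^2;[0,1])$ equal to $0$ on $\{v\leq a\}$ and to $1$ on $\{v\geq a'\}$. Then $\bar\kappa:=\int\kappa\,d\mu\leq1/2$.

On the torus, $M$ is elliptic of index zero and its kernel consists of the constants. Hence the kernel of $M^*$ is spanned by $m$, and the range of $M$ consists of the functions with zero integral with respect to $dx$. So there is $\phi\in C^\infty(\T^2)$ with
\[
-M\phi=(1+g)(\kappa-\bar\kappa),\qquad\min\phi=0.
\]
Lemma~\ref{lem:osc} gives $\phi\leq282$. Take
\[
K(v):=(v-a')_+^r,\qquad\Phi:=1-e^{-\phi}\in[0,1].
\]
Since $-M\Phi=e^{-\phi}(-M\phi+\Gamma(\phi))$, identity \eqref{identity} becomes
\begin{multline*}
\int e^{-\phi}K(v)(-M\phi)\,dx=\int\Phi K''(v)\bigl(fD_1v-\Gamma(v)\bigr)\,dx\\
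+\int e^{-\phi}\bigl(fK'(v)D_1\phi-K(v)\Gamma(\phi)\bigr)\,dx.
\end{multline*}
All the integrands vanish outside $\{v>a'\}$. On that set $-M\phi\geq(1+g)/2$, and completing squares gives
\[
fD_1v-\Gamma(v)\leq\frac{f^2}{4g},\qquad fK'D_1\phi-K\Gamma(\phi)\leq\frac{(K')^2}{K}\,\frac{f^2}{4g}.
\]
Therefore
\[
\int(v-a')_+^r(1+g)\,dx\leq e^{282}\,r^2\int(v-a')_+^{r-2}\,\frac{f^2}{g}\,dx.
\]
We let $a'\downarrow a$ and add the same inequality for $-\zeta$ and the median $-a$. This proves \eqref{gradr}.

Since $\int\partial_i\zeta\,dx=0$, we have $|a|\leq\|V\|_{L^1}$, and so
\begin{equation}\label{median}
\|\partial_i\zeta\|_{L^r}\leq2\|V\|_{L^r}.
\end{equation}
Letting $r\downarrow2$ in \eqref{gradr} we get \eqref{grad2} for smooth $\zeta$. The general case follows by density.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:int}]
Since $u=J\nabla(2\theta-p)$, we have
\begin{equation}\label{utheta}
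|u|^2\leq8|\nabla\theta|^2+1.
\end{equation}

\emph{Step 1: The case $r>2$.} Apply \eqref{gradr} to $\zeta=\theta$, and call $X$ its left hand side. By \eqref{thetaw}, $(L\theta)^2/g\leq g+1/g$. H\"older's inequality for the probability measures $g\,dx$ and $dx$ gives
\[
X\leq Cr^2X^{1-2/r}\bigl(1+\|1/g\|_{L^{r/2}}\bigr).
\]
By \eqref{cov} and Jensen's inequality, $\int g^{-r/2}\,dx=\int\rho^{1+r/2}\,dy\geq1$. So \eqref{Lr} follows from \eqref{median} and \eqref{utheta}. The case $r=2$ is obtained by letting $r\downarrow2$.

\medskip
\emph{Step 2: A truncated estimate.} We claim that, for every $\tau>0$,
\begin{equation}\label{trunc}
\int\min\{|u|^2,\tau^2\}\,dx\leq CI,\qquad\text{where }I:=\int\min\{1/g,\tau^2\}\,dx.
\end{equation}
Set $\omega:=\tau\sqrt g$. Since $1/g\geq\tau^2/4$ on $\{\omega\leq2\}$,
\begin{equation}\label{smallomega}
\tau^2\,|\{\omega\leq2\}|\leq4I.
\end{equation}
If $\int\omega\leq1$, then $|\{\omega\leq2\}|\geq1/2$. Thus $\tau^2\leq8I$, and \eqref{trunc} holds.

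Assume now that $\int\omega>1$. From $\int g=1$ we get $\tau>1$ and $|\{g\leq2\}|\geq1/2$, and hence $I\geq1/4$. Let $\chi$ minimize
\[
\int\Bigl\{\tfrac12A\nabla\chi\cdot\nabla\chi+(\omega-1)\chi\Bigr\}\,dx
\]
among the nonnegative functions in $W^{1,2}(\T^2)$. The functional is coercive on this cone, by Poincar\'e's inequality and the condition $\int(\omega-1)>0$. This is an obstacle problem with smooth coefficients. By the classical theory \cite[Chapter IV]{KS}, $\chi\in W^{2,s}(\T^2)$ for all $s<\infty$, and $L\chi\leq\omega-1$ a.e., with equality in $\Omega:=\{\chi>0\}$. Outside $\Omega$, both $\nabla\chi$ and $\nabla^2\chi$ vanish a.e. Hence
\[
L\chi=(\omega-1)\mathbf 1_\Omega,\qquad\omega\geq1\ \text{ a.e.\ outside }\Omega.
\]
Integrating the equation we find $\int_\Omega\omega=|\Omega|$. So $\omega\leq2$ on at least half of $\Omega$, and \eqref{smallomega} gives
\[
\tau^2|\Omega|\leq8I.
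\]

Now $L(\theta-\chi)=g-\sigma$, where $\sigma:=\omega$ in $\Omega$ and $\sigma:=1$ elsewhere. In $\Omega$ we have $\sigma^2/g=\tau^2$, while $\sigma^2/g=1/g\leq\tau^2$ a.e.\ outside $\Omega$. By \eqref{grad2},
\[
\int|\nabla(\theta-\chi)|^2\,dx\leq C\int\Bigl(g+\frac{\sigma^2}g\Bigr)\,dx\leq C\bigl(1+\tau^2|\Omega|+I\bigr)\leq CI.
\]
Since $\nabla\chi=0$ a.e.\ outside $\Omega$, \eqref{utheta} yields
\[
\int\min\{|u|^2,\tau^2\}\,dx\leq\tau^2|\Omega|+8\int|\nabla(\theta-\chi)|^2\,dx+1\leq CI.
\]

\emph{Step 3: Conclusion.} For $1\leq r<2$ there is $c_r\in(0,\infty)$ such that
\[
\int_0^\infty\min\{s,\tau^2\}\,\tau^{r-3}\,d\tau=c_r\,s^{r/2}\qquad\forall\,s\geq0.
\]
Integrating \eqref{trunc} against $\tau^{r-3}\,d\tau$ we get $\int|u|^r\leq C\int g^{-r/2}$, which gives \eqref{Lr}. Finally, \eqref{trunc} and \eqref{cov} imply
\[
|\{|u|>\tau\}|\leq\frac C{\tau^2}\int\rho\min\{\rho,\tau^2\}\,dy\leq2C\int\frac{\rho^2}{\rho+\tau^2}\,dy.
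\]
Integrating over $\tau\in(k,\infty)$ we obtain \eqref{tail}.
\end{proof}

We turn to densities with two-sided bounds. If $\rho\leq\Lambda$ and $H$ is either $A$ or $\nabla^2P$, then $\operatorname{tr}H^{-1}=\Delta P/g\leq\Lambda\Delta P$. Since $\int\Delta P=2$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{coercive}
\|v\|_{L^1}^2\leq2\Lambda\int Hv\cdot v\,dx\qquad\text{for every vector field }v.
\end{equation}

\begin{proposition}[H\"older continuity of the velocity]\label{prop:hol}
Let $P$ and $\tilde P$ be regular, with dual densities between $\lambda$ and $\Lambda$. There are $\alpha\in(0,1)$ and $C$, depending only on $\lambda,\Lambda$, such that
\[
\|u[P]\|_{C^{0,\alpha}(\T^2)}\leq C,\qquad\|u[P]-u[\tilde P]\|_{L^\infty}\leq C\|\nabla p-\nabla\tilde p\|_{L^1}^{\alpha}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: The H\"older bound.} We pass from the homogeneous estimate \eqref{WZscaled} to the equation $Lw=2$ by a dyadic perturbation argument, in the spirit of \cite{Wa}. For $0<h\leq1$, let $w_{x,h}$ solve $Lw_{x,h}=2$ in $S(x,h)$ with zero boundary values. Since $L(\Lambda P)=2\Lambda g\geq2$, the comparison principle gives $-\Lambda h\leq w_{x,h}\leq0$. Applying \eqref{WZscaled} to $w_{x,h}-w_{x,h/2}$ in $S(x,h/2)$, we get
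\[
|\nabla w_{x,h}(x)-\nabla w_{x,h/2}(x)|\leq Ch^\gamma.
\]
Since $P$ is regular, $S(x,h)$ contains the ball of center $x$ and radius $c_P\sqrt h$. The classical interior gradient estimate then gives $|\nabla w_{x,h}(x)|\leq C_P\sqrt h$, which tends to $0$ with $h$. Summing over the heights $2^{-j}h$ we obtain $|\nabla w_{x,h}(x)|\leq Ch^\gamma$, with $C=C(\lambda,\Lambda)$.

For $x'\in S(x,h/2)$, we use this bound for $w_{x',ch}$ at $x'$, and we apply \eqref{WZscaled} to $w_{x,h}-w_{x',ch}$ in $S(x',ch)\subset S(x,h)$. It follows that
\[
|\nabla w_{x,h}|\leq Ch^\gamma\qquad\text{in }S(x,h/2).
\]

Let $x\in[0,1]^2$. By \eqref{Lr} with $r=4$ and Morrey's inequality, $\osc\psi\leq C$, and so $\osc_{S(x,1)}w\leq C$. We apply \eqref{WZscaled} to $w-w_{x,h}$. With $h=1$ this gives $|\nabla w(x)|\leq C$. For general $h\leq1$ it gives
\[
|\nabla w(x')-\nabla w(x)|\leq Ch^\gamma+Ch^{-2}|x'-x|^{\alpha_0}\qquad\text{if }|x'-x|<ch/2.
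\]
For $|x'-x|$ small we can take $h=|x'-x|^{\alpha_0/4}$. This proves the first estimate.

\medskip
\emph{Step 2: Dependence on $P$.} Let $\e:=\|\nabla p-\nabla\tilde p\|_{L^1}$ and $v:=\nabla\psi-\nabla\tilde\psi$. Testing the two equations \eqref{stream} with $\psi-\tilde\psi$, we get
\[
\int Av\cdot v\,dx=\int(\nabla p-\nabla\tilde p)\cdot v\,dx-\int(A-\tilde A):Z\,dx,\qquad Z:=\nabla\tilde\psi\otimes v.
\]
By Step 1, $v$ and $Z$ are bounded in $C^{0,\alpha}$. Let $Z_\e$ be a mollification of $Z$ at scale $\e$, so that $|Z-Z_\e|\leq C\e^\alpha$ and $|\nabla Z_\e|\leq C\e^{\alpha-1}$. The contribution of $Z-Z_\e$ is at most $C\e^\alpha$, because $A$ and $\tilde A$ have $L^1$ norm at most $2$. After an integration by parts, the contribution of $Z_\e$ is at most $C\e\cdot\e^{\alpha-1}$. So \eqref{coercive} gives $\|v\|_{L^1}\leq C\e^{\alpha/2}$. Interpolation with the $C^{0,\alpha}$ bound gives $\|v\|_{L^\infty}\leq C\|v\|_{L^1}^{\alpha/(2+\alpha)}$, and the second estimate follows after decreasing $\alpha$.
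\end{proof}

\section{Existence of Eulerian solutions for $L^{3/2}$ densities}\label{sec:ex}

We first show that the estimates of Section~\ref{sec:est} apply to the solutions of \cite{ACDF}.

\begin{lemma}\label{lem:approx}
Let $\rho$, $P$ and $u$ be as in Theorem~\ref{thm:dual}. There are regular potentials $P^n_t$, with dual densities between $\lambda$ and $\Lambda$, such that for every $T<\infty$
\[
\nabla P^n\to\nabla P\ \text{ uniformly on }\T^2\times[0,T],\qquad u[P^n_t]\rightharpoonup u\ \text{ in }L^2(\T^2\times(0,T)).
\]
Moreover, for each $r$ and $k$, the field $u_t$ satisfies \eqref{Lr} and \eqref{tail} for a.e.\ $t$, with $\rho_0$ in place of $\rho$.
\end{lemma}

\begin{proof}
We regularize as in \cite{ACDF,Lo}. Let $\sigma^n\geq0$ be mollifiers supported in $B_{1/n}\times(-1/n,0)$, and set
\[
\rho^n:=\rho*\sigma^n,\qquad U^n:=\frac{(\rho U)*\sigma^n}{\rho^n}.
\]
These functions are smooth on $\T^2\times[0,\infty)$ and solve the continuity equation. Let $P^n_t$ be the regular potential with dual density $\rho^n_t$. The implicit function theorem, applied to $\det\nabla^2P^{n*}_t=\rho^n_t$, shows that $\nabla P^{n*}$ and $\nabla P^n$ are smooth in space and time.

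By weak continuity, $\rho^n_{t_n}\rightharpoonup\rho_t$ whenever $t_n\to t$. So $\nabla P^n\to\nabla P$ and $\nabla P^{n*}\to\nabla P^*$ uniformly for $t\leq T$. Since $U$ is continuous, also $U^n\to U$ uniformly for $t\leq T$. As $U_t(\nabla P_t)=J\nabla p_t$, it follows that
\[
E^n_t:=U^n_t(\nabla P^n_t)-J\nabla p^n_t\to0\qquad\text{uniformly on }\T^2\times[0,T].
\]

Let $v^n$ be given by \eqref{vel} with $P^n$ and $U^n$ in place of $P$ and $U$. For $\varphi\in C^\infty(\T^2)$, the integral $\int\varphi(\nabla P_t^{n*})\rho_t^n\,dy$ is constant in time, and its derivative is $\int\nabla\varphi\cdot v^n_t\,dx$. Thus $\nabla\cdot v^n_t=0$. Differentiating $\nabla P_t^{n*}\circ\nabla P^n_t=\mathrm{Id}$ in time, we get
\[
\partial_t\nabla p^n_t+\nabla^2P^n_t\,v^n_t=J\nabla p^n_t+E^n_t.
\]
Set $e:=v^n_t-u[P^n_t]$. By \eqref{isgrad}, $\nabla^2P^n_t\,e-E^n_t$ is the gradient of a periodic function. Since $e$ is divergence-free, $\int\nabla^2P^n_t\,e\cdot e=\int E^n_t\cdot e$, and \eqref{coercive} gives
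\begin{equation}\label{close}
\sup_{t\leq T}\|v^n_t-u[P^n_t]\|_{L^1}\leq2\Lambda\sup_{t\leq T}\|E^n_t\|_{L^\infty}\to0.
\end{equation}

By \eqref{Lr}, the fields $u[P^n_t]$ are bounded in $L^2(\T^2\times(0,T))$. Let $\bar u$ be a weak limit point. Given $\varphi\in C_c^\infty(\R^2\times(0,T))$, we test \eqref{dual} with $\varphi\nabla P^*\in W^{1,1}$, which is allowed because $\rho$ and $U$ are bounded. We find
\[
\int_0^T\!\!\int_{\R^2}\varphi_t(\nabla P_t)\,u_t\,dx\,dt=-\int_0^T\!\!\int_{\R^2}(\partial_t\varphi_t+U_t\cdot\nabla\varphi_t)\,\nabla P^*_t\,\rho_t\,dy\,dt.
\]
The same identity holds for $P^n,v^n,U^n,\rho^n$. By \eqref{close} we can pass to the limit in it, and we obtain the identity above with $\bar u$ in place of $u$. Since $(x,t)\mapsto(\nabla P_t(x),t)$ is a homeomorphism, $\bar u=u$.

Finally, Jensen's inequality and \eqref{casimir} give $\int\Theta(\rho^n_t)\leq\int\Theta(\rho_0)$ for convex $\Theta$. So $u[P^n_t]$ satisfies \eqref{Lr} and \eqref{tail} with $\rho_0$ on the right hand side. The fields which satisfy one of these bounds for a.e.\ $t$ form a closed convex subset of $L^1(\T^2\times(0,T))$. Hence the bounds pass to the weak limit.
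\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\eta^j\geq0$ be mollifiers on $\T^2$, and set
\[
\rho_0^j:=\Bigl(1-\frac1j\Bigr)\rho_0*\eta^j+\frac1j.
\]
Each $\rho^j_0$ is bounded away from zero and infinity, and $\rho_0^j\to\rho_0$ in $L^1$. By Jensen's inequality, $\int\Theta(\rho^j_0)\leq\int\Theta(\rho_0)$ for every convex $\Theta$. Let $(p^j,u^j)$ be the corresponding solutions from Theorem~\ref{thm:dual}, normalized by $\int p^j_t=0$. By Lemma~\ref{lem:approx}, the fields $u^j$ satisfy \eqref{mainest}, and
\[
\sup_j\ \operatorname*{ess\,sup}_{t>0}\int(|u^j_t|-k)_+\,dx\leq C\int\rho_0^{3/2}\arctan\bigl(\sqrt{\rho_0}/k\bigr)\,dy.
\]
Since $\rho_0\in L^{3/2}$, the right hand side tends to $0$ as $k\to\infty$. So the sequence $u^j$ is equi-integrable. By the Dunford--Pettis theorem, a subsequence converges weakly in $L^1(\T^2\times(0,T))$, for every $T<\infty$, to a field $u$. This field is divergence-free for a.e.\ $t$ and satisfies \eqref{mainest}.

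By convexity, the fields $\nabla p^j_t$ are uniformly bounded in $L^\infty\cap BV(\T^2)$, so they lie in a compact subset of $L^1(\T^2)$. By \eqref{weak} and the $L^1$ bound on $u^j_t$, the curves $t\mapsto\nabla p^j_t$ are uniformly Lipschitz with values in the dual of $C^1(\T^2)$. The Arzel\`a--Ascoli theorem gives a further subsequence with $\nabla p^j\to\nabla p$ in $C([0,T],L^1(\T^2))$ for every $T<\infty$. Each $P_t$ is admissible. By stability, the limit at time $0$ is the given $\nabla p_0$.

The only nonlinear term in \eqref{weak} is $J\nabla p^j\,(u^j\cdot\nabla\phi)$. Its first factor is uniformly bounded and converges in measure, while the second is equi-integrable and converges weakly in $L^1$. By Egorov's theorem the product converges weakly, and so $(p,u)$ satisfies \eqref{weak}.
\end{proof}

\section{Nonexistence below the critical exponent}\label{sec:non}

The obstruction is a segment along which the Hessian of $P_0$ degenerates.

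\begin{proof}[Proof of Theorem~\ref{sharp}]
\emph{Step 1: The initial datum.} Since $2(q-1)<r$, we can fix $\beta$ with
\[
\beta>1+\frac1r,\qquad\beta\neq2,\qquad2(\beta-1)(q-1)<1.
\]
Let $d:=\dist(x_1,\Z)$. Choose functions $a,b,k$ of one variable as follows:
\begin{enumerate}
\item[-] $a-x_1^2/2$ is periodic and $a''=c_\beta d^{\beta-2}$, where $c_\beta$ is such that $a''$ has average $1$;
\item[-] $b$ is smooth and convex, $b-x_2^2/2$ is periodic, $b''=0$ on $[-\frac18,\frac18]$, and $b''\geq1$ on $[\frac16,\frac56]$;
\item[-] $k$ is periodic, smooth and positive outside $\Z$, and $k=d^\beta$ where $d\leq\frac14$.
\end{enumerate}
Define
\[
P_0(x):=a(x_1)+b(x_2)-\e\,k(x_1)\cos(2\pi x_2).
\]
This function is $C^1$ on $\R^2$ and $C^2$ on $\{d>0\}$. For small $\e>0$ we have on $\{d>0\}$
\[
\partial_{11}P_0\geq c\,d^{\beta-2},\qquad\partial_{22}P_0\geq c\,\e\,d^\beta,\qquad|\partial_{12}P_0|\leq C\e\,d^{\beta-1},
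\]
with $c,C>0$ independent of $\e$. We fix $\e$ so small that $\det\nabla^2P_0\geq c'd^{2\beta-2}$ for some $c'>0$. Then $P_0$ is admissible, and $\nabla P_0$ is a diffeomorphism of $\{d>0\}$ onto its image. So $P_0$ has a dual density $\rho_0$, and
\[
\int\rho_0^q\,dy=\int(\det\nabla^2P_0)^{1-q}\,dx\leq C\int d^{-2(\beta-1)(q-1)}\,dx<\infty.
\]

Let $R:=(0,\frac14)\times(-\frac18,\frac18)$ and $L\zeta:=\cof(\nabla^2P_0):\nabla^2\zeta$. In $R$, up to an affine function, $P_0$ is the product of $x_1^\beta$ and a smooth function of $x_2$. Fix $\eta\in C_c^\infty(R)$ with $\int\eta=1$, and set $\eta_\delta(x):=\eta(x_1/\delta,x_2)$ for $0<\delta\leq1$. By homogeneity,
\begin{equation}\label{scaling}
L\eta_\delta(x)=\delta^{\beta-2}\,(L\eta)(x_1/\delta,x_2).
\end{equation}

\emph{Step 2: The equation at small times.} Suppose that $(p,u)$ is a solution with $u\in L^\infty((0,T),L^r)$. Below, $t$ stays outside a suitable null set. By \eqref{weak}, $\nabla p_t\rightharpoonup\nabla p_0$ as $t\to0$. Since the functions $P_t$ are convex and $P_0\in C^1$, it follows that
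\begin{equation}\label{unif}
\|\nabla p_t-\nabla p_0\|_{L^\infty}\to0\qquad\text{as }t\to0.
\end{equation}

Test functions depending only on time show that $\int u_t=0$. Hence $u_t=J\nabla\psi_t$, with $\psi_t$ bounded in $W^{1,r}(\T^2)$. Given $\varphi\in C^\infty(\T^2)$, we test the $i$-th component of \eqref{weak} with $\partial_i\varphi$ times a function of $t$, and we sum over $i$. The time derivative drops out, because $\int J\nabla p_t\cdot\nabla\varphi=0$. What remains is
\[
\int\bigl(\cof(\nabla^2\varphi)\nabla p_t+\nabla\varphi\bigr)\cdot\nabla\psi_t\,dx=\int\nabla p_t\cdot\nabla\varphi\,dx.
\]
Take $\varphi=\eta_\delta$ with $\delta$ fixed. By \eqref{unif}, replacing $p_t$ with $p_0$ causes an error which vanishes as $t\to0$. Since $\nabla\cdot(\cof(\nabla^2\varphi)\nabla p_0+\nabla\varphi)=L\varphi$, we get $\int\psi_tL\eta_\delta\to\int\eta_\delta\Delta p_0$. On the other hand, $\int_R\frac12|x|^2L\eta_\delta=\int_R\eta_\delta\Delta P_0$. So $w_t:=|x|^2/2-\psi_t$ satisfies
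\begin{equation}\label{limit}
\lim_{t\to0}\int_Rw_t\,L\eta_\delta\,dx=2\int_R\eta_\delta\,dx=2\delta.
\end{equation}

\emph{Step 3: The contradiction.} Let $R_\delta:=R\cap\{x_1<\delta/4\}$, and let $w_t(0,\cdot)$ be the trace of $w_t$ on $\{x_1=0\}$. By H\"older's inequality,
\[
\int_{R_\delta}|w_t(x)-w_t(0,x_2)|\,dx\leq\delta\int_{R_\delta}|\partial_1w_t|\,dx\leq C\delta^{2-1/r}.
\]
Set $\ell_t:=\int_Rw_t(0,x_2)\,L\eta(x)\,dx$. Then \eqref{scaling} gives
\[
\Bigl|\int_Rw_t\,L\eta_\delta\,dx-\ell_t\,\delta^{\beta-1}\Bigr|\leq C\delta^{\beta-1/r},
\]
with $C$ independent of $t$ and $\delta$. The numbers $\ell_t$ are bounded and do not depend on $\delta$. Let $\ell$ be a limit point as $t\to0$. By \eqref{limit},
\[
|2-\ell\,\delta^{\beta-2}|\leq C\delta^{\beta-1-1/r}\qquad\forall\,\delta\in(0,1].
\]
Thus $\ell\,\delta^{\beta-2}\to2$ as $\delta\to0$, which is impossible because $\beta\neq2$.
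\end{proof}

\section{Continuity of the velocity and uniqueness of its Regular Lagrangian Flow}\label{sec:flow}

We use the notion of flow of \cite{Am}, in the form given in \cite[Definition 5.1]{ACDF}.

\begin{definition}
A Borel map $F:\T^2\times[0,\infty)\to\T^2$ is a \emph{Regular Lagrangian Flow} of a vector field $v$ if:
\begin{enumerate}
\item[(a)] for a.e.\ $x$, the curve $t\mapsto F_t(x)$ is a locally absolutely continuous integral curve of $v$ starting at $x$;
\item[(b)] $(F_t)_\sharp\Leb\leq C\Leb$, with $C$ independent of $t$.
\end{enumerate}
Two flows are identified if their curves agree for a.e.\ $x$.
\end{definition}

\begin{proof}[Proof of Theorem~\ref{holder}]
\emph{Step 1: H\"older continuity.} Let $P^n_t$ be given by Lemma~\ref{lem:approx}. By Proposition~\ref{prop:hol}, the fields $u[P^n_t]$ form a Cauchy sequence in the uniform norm on $\T^2\times[0,T]$, for every $T<\infty$. Their limit is a representative of $u$, and for all $s,t\geq0$
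\begin{equation}\label{holst}
\|u_t\|_{C^{0,\alpha}(\T^2)}\leq C,\qquad\|u_t-u_s\|_{L^\infty}\leq C\|\nabla p_t-\nabla p_s\|_{L^1}^\alpha.
\end{equation}
Since $u_t$ is bounded and divergence-free, and $p_t\in W^{2,1}(\T^2)$, we can rewrite \eqref{weak} as
\begin{equation}\label{strong}
\partial_t\nabla P_t+\nabla^2P_t\,u_t=J\nabla p_t=U_t(\nabla P_t).
\end{equation}
As $\int|\nabla^2P_t|\leq2$, the derivative $\partial_t\nabla p_t$ is bounded in $L^1(\T^2)$ uniformly in time. Hence $\|\nabla p_t-\nabla p_s\|_{L^1}\leq C|t-s|$, and \eqref{holst} gives the H\"older estimate in space and time.

\medskip
\emph{Step 2: Uniqueness of the flow.} A flow exists by \cite[Theorem 5.2]{ACDF}. For uniqueness we follow the route proposed in \cite[Section 6]{ACDF}, where the missing ingredient was enough integrability of $u$.

Let $F$ be a Regular Lagrangian Flow of $u$, and fix $T<\infty$. By Step 1, $\nabla p$ is continuous and belongs to $W^{1,1}(\T^2\times(0,T))$. Take smooth fields $Y^j$ converging to $\nabla p$ uniformly and in $W^{1,1}$. By (b),
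\[
\int_0^T\!\!\int\bigl|(\partial_t+u\cdot\nabla)(Y^j-\nabla p)\bigr|(F_t(x),t)\,dx\,dt\leq C(1+\|u\|_{L^\infty})\,\|Y^j-\nabla p\|_{W^{1,1}}\to0.
\]
So, along a subsequence and for a.e.\ $x$, we can pass to the limit in $L^1(0,T)$ in the chain rule for $t\mapsto Y^j_t(F_t(x))$. It follows that $t\mapsto\nabla P_t(F_t(x))$ is absolutely continuous. By \eqref{strong} and (b), its derivative is $U_t(\nabla P_t(F_t(x)))$.

Therefore $G_t:=\nabla P_t\circ F_t\circ\nabla P_0^*$ satisfies (a) for the field $U$. It also satisfies (b), with constant $C\Lambda/\lambda$. Since $U$ is bounded, divergence-free and $BV$ in space, its flow $G$ is unique \cite{Am}. Hence $F_t=\nabla P_t^*\circ G_t\circ\nabla P_0$ is unique as well.
\end{proof}

\section{Open problems}\label{sec:open}

For $\rho_0\in L^\infty$ we have shown that the velocity is exponentially integrable, and that it is bounded if also $1/\rho_0\in L^\infty$. We do not know whether it is bounded without the lower bound on $\rho_0$.

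The proof of Theorem~\ref{sharp} uses that the norm of $u_t$ stays bounded as $t\to0$, as Definition~\ref{def} requires for $r=1$. It does not exclude solutions whose velocity is only integrable in space and time.

Our estimates rely on the stream function and on the topology of the plane, so they give no information in three dimensions. We have not treated planar domains with boundary. Finally, we do not address uniqueness for the Cauchy problems \eqref{SG} and \eqref{dual}, even under \eqref{pinch}.

\appendix
\section{From physical to partial Legendre variables}

\begin{proof}[Proof of Lemma~\ref{lem:PL}]
Write $P_{ij}:=\partial_{ij}P$. The chain rule gives $\partial_1=P_{11}D_1$ and $\partial_2=P_{12}D_1+D_2$. Hence, for smooth $\zeta$ and $\varphi$,
\begin{align*}
A\nabla\zeta\cdot\nabla\varphi&=P_{22}\,\partial_1\zeta\,\partial_1\varphi-P_{12}(\partial_1\zeta\,\partial_2\varphi+\partial_2\zeta\,\partial_1\varphi)+P_{11}\,\partial_2\zeta\,\partial_2\varphi\\
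&=P_{11}\bigl(g\,D_1\zeta\,D_1\varphi+D_2\zeta\,D_2\varphi\bigr).
\end{align*}
We take $\varphi$ with compact support, integrate over $\R^2$, and use $dz=P_{11}\,dx$. This gives
\[
D_1(gD_1\zeta)+D_2^2\zeta=m\,L\zeta.
\]
Applying $D_1$ and using $D_1\zeta=m\,\partial_1\zeta$, we obtain (i). The choice $\zeta=x_1$ gives $M^*m=0$.

For (ii), consider the partial Legendre transform
\[
Q(z):=\max_{s\in\R}\bigl\{sz_1-P(s,z_2)\bigr\}=z_1x_1-P(x).
\]
We have $D_1Q=x_1$ and $D_2Q=-\partial_2P$. So $D_1^2Q=m$ and $D_2^2Q=-(P_{22}-P_{12}^2/P_{11})=-gm$, which means that $MQ=0$. Moreover $Q=(z_1^2-z_2^2)/2+\hat p$, where
\[
\hat p(z):=\max_{s\in\R}\Bigl\{-\frac{(z_1-s)^2}2-p(s,z_2)\Bigr\}.
\]
Thus $\hat p$ is smooth and periodic, and $M\hat p=1-g$. Its values lie between $-\max p$ and $-\min p$. Finally $|p|\leq1/2$, because $p$ has zero average and both $|\nabla p|$ and the diameter of $\T^2$ are at most $\sqrt2/2$.
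\end{proof}

\end{document}
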